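\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{On orthogonal pairs, unit distances and product-free sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that when a two-row integral $\int_{O_n}1_A(u_1)1_B(u_2)\,du$ vanishes, so do its continuations to lower values of the dimension $n$. It follows that Kalai's double cap conjecture holds up to an absolute constant. By the same method, the chromatic number of $\R^n$ is at least $(2-o(1))^n$, and the product-free subsets of $SO_n$ and $SU_n$ have exponentially small measure. The last result answers a question of Gowers.
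\end{abstract}

\maketitle

\section*{Introduction}

Several extremal problems in geometry ask how large a set can be, given that a certain group integral vanishes. The basic example involves the first two rows $u_1,u_2$ of a Haar distributed orthogonal matrix, and two functions on the sphere:
$$I(f,g)=\int_{O_n}f(u_1)g(u_2)\,du$$

If $A\subset S^{n-1}$ contains no two orthogonal vectors, then $I(1_A,1_A)=0$. Witsenhausen \cite{wit} asked for the supremum $\alpha_n$ of the normalized measures $\sigma(A)$ of such sets. Kalai's ``double cap conjecture'' \cite{kal} says that the best set is $\{|x_1|>1/\sqrt2\}$, whose measure is asymptotic to $\sqrt{8/\pi n}\cdot2^{-n/2}$. Frankl and Wilson \cite{fwi} and Raigorodskii \cite{ra1} proved bounds of type $\alpha_n\leq(b+o(1))^{-n}$, with $b$ well below $\sqrt2$. For small $n$, see \cite{bko}, \cite{dov}.

Our starting point is the work of Banica, Collins and Schlenker \cite{bcs}, who computed $I(f,g)$ for monomials. They treat $n$ as a variable, and they prove a ``transmutation formula'': after normalization, multiplying the integrand by the square of an unused coordinate has the same effect as replacing $n$ by $n+2$.

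An indicator function has no unused coordinate, so we take over the idea rather than the formula, and we run it downwards. Differentiating the integrand lowers the dimension, and it does not enlarge supports. Thus one vanishing integral produces about $n/2$ of them, and these can be combined by means of a Chebyshev polynomial.

\medskip

\noindent {\bf Theorem A.} {\em There is an absolute constant $C$ such that, for measurable $A,B\subset S^{n-1}$:
$$I(1_A,1_B)=0\implies\sqrt{\sigma(A)\sigma(B)}\leq\frac{C}{\sqrt n}\cdot2^{-n/2}$$
In particular $\alpha_n^{1/n}\to1/\sqrt2$, and the double cap is optimal up to a constant factor.}

\medskip

The flat version of the question is the Hadwiger--Nelson problem. Let $\chi(\R^n)$ be the least number of colors needed for $\R^n$, if points at distance $1$ must get different colors, and define $\chi(\Q^n)$ in the same way. Let $m_1(\R^n)$ be the supremum of the upper densities of the measurable sets avoiding distance $1$.

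The best asymptotic bounds known to us are as follows. The lower bound on $\chi$ is due to Raigorodskii \cite{ra2}, improving on \cite{fwi}, the upper bound to Larman and Rogers \cite{lro}, and the bound on $m_1$ to Bachoc, Passuello and Thiery \cite{bpt}:
$$(1.239\ldots+o(1))^n\leq\chi(\R^n)\leq(3+o(1))^n,\qquad m_1(\R^n)\leq(1.268+o(1))^{-n}$$

A conjecture in \cite{lro} would give $m_1(\R^n)\leq2^{-n}$. We reach this exponent, and we reach it for arbitrary colorings too, measurable or not.

\medskip

\noindent {\bf Theorem B.} {\em For $n\geq5$ and $m=\lfloor(n-1)/2\rfloor$ we have
$$\chi(\R^n)\geq\chi(\Q^n)\geq\frac{1}{2m}\binom{2m}{m},\qquad m_1(\R^n)\leq2m\binom{2m}{m}^{-1}$$
and hence $\chi(\R^n)$ and $1/m_1(\R^n)$ are at least $cn^{-3/2}2^n$, with $c>0$ absolute.}

\medskip

Finally, a subset $A$ of a group is called product-free if $AA\cap A=\emptyset$. Gowers \cite{gow} proved that such subsets of $SU_n$ have measure at most $n^{-1/3}$, and asked whether the measure must be exponentially small. Ellis, Kindler, Lifshitz and Minzer \cite{ekl} obtained $\exp(-cn^{1/3})$. The answer to the question is yes, for all the compact simple groups.

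\medskip

\noindent {\bf Theorem C.} {\em Let $G$ be a compact connected simple Lie group, with Haar probability measure $\mu$ and dual Coxeter number $h$. For measurable $A,B,C\subset G$ we have:
$$AB\cap C=\emptyset\implies\mu(A)\mu(B)\mu(C)\leq e^{-h/20000}$$
In particular the product-free subsets of $SO_n$ and $SU_n$ have measure at most $e^{-cn}$.}

\medskip

This is optimal up to the value of $c>0$. On the other hand, we do not prove the exact forms of the double cap conjecture and of the inequality $m_1(\R^n)\leq2^{-n}$. We miss them by factors $O(1)$ and $O(n^{3/2})$.

Most of the tools are classical. Spectral bounds for distance-avoiding sets come from \cite{bno}, \cite{ova}, where a single spherical average is used for each forbidden distance. Changing the dimension by differentiation is familiar from the wave equation, and from Matheron's work \cite{mat}. Our contribution is to use the lower-dimensional averages as extra constraints, and to find the combinations giving the above bounds. The sources for the passage from densities to colorings are discussed in section 6.

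The plan is the following: 1 is a preliminary section, in 2-3 we develop the transmutation principle and prove Theorem A, in 4-6 we prove Theorem B, and in 7 we prove Theorem C. Section 8 lists what is left open.

\section{Two-row integrals}

All sets are measurable, except for the color classes in section 6. We denote by $\sigma$ the uniform probability measure on $S^{n-1}$, and by $T_k$ the Chebyshev polynomials, given by $T_k(\cos\theta)=\cos k\theta$. For $k\geq1$, the leading coefficient of $T_k$ is $2^{k-1}$.

\begin{definition}
The Funk transform $Rg(x)$ is the average of $g$ over the great sphere orthogonal to $x$. Equivalently, for real $f,g\in L^2(S^{n-1})$ we have $I(f,g)=\langle f,Rg\rangle$.
\end{definition}

The space $L^2(S^{n-1})$ is the orthogonal sum of the spaces $H_k$ of spherical harmonics of degree $k$, and $-\Delta$ acts on $H_k$ as $k(k+n-2)$. We put $\nu=(n-2)/2$, and we let $D$ be the operator acting on $H_k$ as $k+\nu$. Thus $D^2=\nu^2-\Delta$.

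The spectrum of $R$ is well known, and comes from the one-row integrals over $O_{n-1}$.

\begin{proposition}
The operator $R$ acts on $H_{2l}$ as the following scalar:
$$(-1)^l\,\frac{1\cdot3\cdots(2l-1)}{(n-1)(n+1)\cdots(n+2l-3)}$$
\end{proposition}

\begin{proof}
Since $R$ commutes with $O_n$, it is scalar on $H_{2l}$. By applying it to the harmonic $(x_1+ix_2)^{2l}$ and evaluating at $(1,0,\ldots,0)$, we see that the scalar is $\int_{O_{n-1}}(iu_{11})^{2l}du$. This integral is given by the one-row formula \cite[Theorem 1.2]{bcs}.
\end{proof}

We also need the fact that weak derivatives are local, even on sets with no interior.

\begin{lemma}
On $\R^n$, or on a closed Riemannian manifold, the following hold:
\begin{enumerate}
\item If $F,\nabla F\in L^2$, then $\nabla F=0$ almost everywhere on $\{F=0\}$.

\item If $F,\Delta F\in L^2$, then $\Delta F=0$ almost everywhere on $\{F=0\}$.
\end{enumerate}
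\end{lemma}

\begin{proof}
The first assertion is \cite[Lemma 7.7]{gtr}, applied in charts to the real and imaginary parts of $F$. In the second one, $F$ has two derivatives in $L^2$ by elliptic regularity. So we can apply the first assertion to $F$, and then to its partial derivatives.
\end{proof}

\section{The transmutation principle}

In this section $n\geq4$. We place $R$ in a family of operators indexed by a formal dimension, while keeping the functions fixed.

\begin{definition}
For real $j\geq0$ we put
$$M_j(s)=\int_{-\pi/2}^{\pi/2}\cos(s\varphi)(\cos\varphi)^j\,d\varphi$$
and we say that the operator $M_j(D)$ has ``formal dimension'' $2j+4$.
\end{definition}

Since $|M_j|\leq\pi$, these operators are bounded on $L^2(S^{n-1})$. The next statement shows that formal dimension $n$ gives the two-row integral, and that formal dimension $n+2$ gives a product of two one-row integrals.

\begin{proposition}
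For an even function $g\in L^2(S^{n-1})$, the following hold:
\begin{enumerate}
\item $M_{\nu-1}(D)g=c_nRg$, for a constant $c_n>0$.

\item $M_\nu(D)g$ is the constant function $\pi2^{-\nu}\int g\,d\sigma$.

\item $M_j(D)g=0$ when $\nu-j$ is a positive even integer.

\item Transmutation: $(j^2-D^2)M_j(D)g=j(j-1)M_{j-2}(D)g$, for $j\geq2$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use Cauchy's beta integral \cite[5.12.5]{dlm}:
$$M_j(s)=\frac{\pi\,\Gamma(j+1)}{2^j\,\Gamma\left(1+\frac{j+s}{2}\right)\Gamma\left(1+\frac{j-s}{2}\right)}$$

The functional equation of $\Gamma$ gives $(j^2-s^2)M_j=j(j-1)M_{j-2}$, which is (4). Since $g$ is even, for the other assertions we only need the values $s=\nu+2l$, with $l=0,1,2,\ldots$

At $j=\nu-1$ the gamma factors in the denominator are $\Gamma(\nu+l+1/2)\Gamma(1/2-l)$. So the value at $l=0$ is positive, and passing from $l$ to $l+1$ multiplies the value by $-(2l+1)/(n+2l-1)$. By Proposition 1.2, this proves (1).

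At $j=\nu-2i$ the denominator contains $\Gamma(1-i-l)$, which has a pole unless $i=l=0$. In the case $i=l=0$ the value is $\pi2^{-\nu}$. This proves (2) and (3).
\end{proof}

\begin{theorem}
Let $A=-A$ and $B=-B$ satisfy $I(1_A,1_B)=0$. Then
$$M_j(D)1_B=0\quad\text{almost everywhere on }A$$
for every $j\geq0$ such that $\nu-j$ is a positive integer.
\end{theorem}

\begin{proof}
Put $F_j=M_j(D)1_B$. When $\nu-j$ is even we have $F_j=0$, so it remains to treat $j=\nu-1,\nu-3,\ldots$, and we do this by downward induction.

The function $F_{\nu-1}=c_nR1_B$ is nonnegative, and its integral over $A$ is zero. Hence it vanishes almost everywhere on $A$.

Assume now that $F_j$ vanishes almost everywhere on $A$, with $j\geq2$. By transmutation:
$$\Delta F_j=(\nu^2-j^2)F_j+j(j-1)F_{j-2}$$

The right side is in $L^2$. By Lemma 1.3 (2) the left side vanishes almost everywhere on $A$, and therefore so does $F_{j-2}$.
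\end{proof}

For compact sets with no orthogonal pair, the mechanism is very simple: $R1_B$ vanishes on a neighborhood of $A$, and so do its derivatives. What matters is that about $n/2$ of these derivatives are still given by bounded operators.

\section{The double cap}

We now combine the above relations. For $n\geq4$ we write $\nu=m+\delta$, where $m\geq1$ is an integer and $\delta\in\{0,1/2\}$.

\begin{lemma}
Let $q$ be a real polynomial of degree $m$, with leading coefficient $2^{2m-1}$, and put:
$$Q(s)=\int_{-\pi/2}^{\pi/2}\cos(s\varphi)(\cos\varphi)^\delta q(\cos\varphi)\,d\varphi$$
If $I(1_A,1_B)=0$, then $\sqrt{\sigma(A)\sigma(B)}\leq\frac{8}{\pi}\cdot2^{-n/2}\sup_{s\geq\nu}|Q(s)|$.
\end{lemma}

\begin{proof}
Replacing $A,B$ by $A\cup(-A),B\cup(-B)$ preserves the hypothesis, so we may assume that both sets are symmetric.

The function $Q$ is equal to $2^{2m-1}M_\nu$, plus a linear combination of $M_{\nu-1},\ldots,M_\delta$. By Theorem 2.3 and Proposition 2.2 (2), we get:
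$$\langle1_A,Q(D)1_B\rangle=\pi\,2^{2m-1-\nu}\sigma(A)\sigma(B)$$

The left side is at most $\sqrt{\sigma(A)\sigma(B)}\,\sup_{s\geq\nu}|Q(s)|$. Since $2m-1-\nu\geq\nu-2=n/2-3$, the result follows.
\end{proof}

The choice $q(x)=T_m(2x-1)$ gives $|Q|\leq\pi$, and so the explicit bound $\alpha_n\leq8\cdot2^{-n/2}$. The remaining factor $\sqrt n$ comes from the oscillation of the integrand.

\begin{theorem}
If $I(1_A,1_B)=0$, then $\sqrt{\sigma(A)\sigma(B)}\leq Cn^{-1/2}2^{-n/2}$, where $C$ is an absolute constant.
\end{theorem}

\begin{proof}
We may assume $n\geq4$. We use Lemma 3.1, with the following polynomial:
$$q(x)=T_m(2x-1)-T_{m-1}(2x-1)$$

We parametrize $[0,\pi/2]$ by $\varphi(\theta)=2\arcsin(2^{-1/2}\sin(\theta/2))$, with $\theta\in[0,\pi]$. This is a smooth function, and $2\cos\varphi-1=\cos\theta$. Hence:
$$q(\cos\varphi)=-2\sin(\theta/2)\sin((m-1/2)\theta)$$

With $w(\theta)=\sin(\theta/2)(\cos(\theta/2))^{2\delta}\varphi'(\theta)$, our integral becomes:
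$$Q(s)=-4\int_0^\pi w(\theta)\cos(s\varphi(\theta))\sin((m-1/2)\theta)\,d\theta$$

Since $2\delta\in\{0,1\}$, the amplitude $w$ is one of two fixed smooth functions on $[0,\pi]$, and $w(0)=0$. As for the phase, we have:
$$\varphi'(\theta)=\frac{\cos(\theta/2)}{(1+\cos^2(\theta/2))^{1/2}},\qquad-\varphi''(\theta)=\frac{\sin(\theta/2)}{2(1+\cos^2(\theta/2))^{3/2}}\geq\frac{\theta}{18}$$

Van der Corput's lemma \cite[Chapter VIII]{ste} states that $|\int_Je^{i\Phi}|\leq8\lambda^{-1/2}$, for any smooth real function $\Phi$ with $|\Phi''|\geq\lambda$ on an interval $J$. Thus for $0<\tau\leq\pi$ the integrals
$$V_\pm(\tau)=\int_\tau^\pi e^{i(s\varphi(\theta)\pm(m-1/2)\theta)}\,d\theta$$
satisfy $|V_\pm(\tau)|\leq34(s\tau)^{-1/2}$. Now $Q(s)$ is a combination, with absolute coefficients, of the following two integrals and of their conjugates:
$$\int_0^\pi w(\theta)e^{i(s\varphi(\theta)\pm(m-1/2)\theta)}\,d\theta=\int_0^\pi w'(\tau)V_\pm(\tau)\,d\tau$$

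Since $\tau^{-1/2}$ is integrable, we obtain $Q(s)=O(s^{-1/2})$, uniformly in $m$. Together with $s\geq\nu\geq n/4$, this finishes the proof.
\end{proof}

The double cap contains no orthogonal pair, and its measure is:
$$\frac{2\,\Gamma(n/2)}{\sqrt\pi\,\Gamma((n-1)/2)}\int_{1/\sqrt2}^1(1-t^2)^{(n-3)/2}\,dt\sim\sqrt{\frac{8}{\pi n}}\cdot2^{-n/2}$$

So $\alpha_n$ has exact order $n^{-1/2}2^{-n/2}$, and Theorem A is proved.

\section{Unit distances}

In this section and in the next one we work in $\R^n$, with $n=2m+1$ and $m\geq1$. We write $|A|$ for Lebesgue measure, and $\widehat g(\xi)=\int g(x)e^{-ix\cdot\xi}dx$. For a bounded function $N$ on $\R^n$, we let $\Op(N)$ be the operator on $L^2(\R^n)$ which multiplies $\widehat g$ by $N$.

\begin{definition}
Let $A\subset\R^n$ be a bounded set.
\begin{enumerate}
\item $A$ is called ``free'' if $\iint1_A(x)1_A(x+v)\,d\sigma(v)\,dx=0$.

\item A bounded function $N$ is called ``null'' for $A$ if $\Op(N)g=0$ almost everywhere on $A$, for every $g\in L^2$ vanishing outside $A$.
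\end{enumerate}
\end{definition}

The null functions form a linear space. Multiplication by a coordinate and differentiation give two operations on this space.

\begin{lemma}
Let $N$ be null for a bounded set $A$.
\begin{enumerate}
\item If $N$ is $C^1$, with bounded gradient, then each $\partial N/\partial\xi_k$ is null.

\item If $|\xi|N(\xi)$ is bounded, then each $\xi_kN$ is null.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g\in L^2$ vanish outside $A$. Then $x_kg$ has the same properties, and so (1) follows from the commutation relation:
$$x_k\Op(N)g-\Op(N)(x_kg)=i\Op(\partial N/\partial\xi_k)g$$

In (2) the function $F=\Op(N)g$ has partial derivatives $i\Op(\xi_kN)g\in L^2$. These vanish almost everywhere on $A$, by Lemma 1.3 (1).
\end{proof}

The role of the functions $M_j$ is now played by the following functions:
$$N_j(s)=\int_{-1}^1\cos(st)(1-t^2)^j\,dt$$

Up to a positive constant, $N_j(s)$ is the one-row integral $\int_{O_{2j+3}}\cos(su_{11})\,du$. So the true dimension is at $j=m-1$, and $j\to j-1$ is the transmutation $n\to n-2$.

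\begin{theorem}
Let $A$ be free, and let $P$ be a polynomial of degree at most $2m-1$. Then
$$\xi\mapsto\int_{-1}^1P(t)\cos(t|\xi|)\,dt$$
is a null function for $A$.
\end{theorem}

\begin{proof}
The odd part of $P$ contributes nothing, and its even part is a combination of the polynomials $(1-t^2)^j$ with $0\leq j\leq m-1$. So we must prove that $N_j(|\xi|)$ is null for these values of $j$.

At $j=m-1$ the operator is a multiple of the convolution by $\sigma$. Since $A$ is free, for almost every $x\in A$ we have $x+v\notin A$ for almost every $v$. Thus $N_{m-1}(|\xi|)$ is null.

Assume that $N(\xi)=N_j(|\xi|)$ is null, with $j\geq1$. An integration by parts gives:
$$sN_j'(s)=-\int_{-1}^1\cos(st)\,\frac{d}{dt}\left(t(1-t^2)^j\right)dt=2jN_{j-1}(s)-(2j+1)N_j(s)$$

The function $N$ is smooth, because $N_j$ is even and entire. Its gradient is bounded, and by the above formula $|\xi||\nabla N|$ is bounded too. By applying the two parts of Lemma 4.2 in turn, we conclude that the following function is null:
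$$\sum_k\xi_k\frac{\partial N}{\partial\xi_k}=2jN_{j-1}(|\xi|)-(2j+1)N_j(|\xi|)$$

Hence $N_{j-1}(|\xi|)$ is null, and the induction is complete.
\end{proof}

\section{The density bound}

We look for a null function which is bounded from below by $-1$, and very large at the origin. We use the following notation:
$$b_m=\frac{(2m-1)!}{(m!)^2}=\frac{1}{2m}\binom{2m}{m}$$

The construction starts from a positive definite spline, whose knots are then moved to the endpoints $\pm1$.

\begin{lemma}
There is a real polynomial $P$ of degree at most $2m-1$ such that
$$Q(s)=\int_{-1}^1P(t)\cos(st)\,dt$$
satisfies $1+Q(s)\geq0$ for all real $s$, and $1+Q(0)\geq b_m$.
\end{lemma}

\begin{proof}
Consider the following signed measure on $[-1,1]$, of total variation $1$:
$$L=\frac{1}{2m}\sum_{k=0}^{2m-1}(-1)^k\delta_{\cos(k\pi/m)}$$

We have $\int T_j\,dL=\frac{1}{2m}\sum_k\cos((j+m)k\pi/m)$, which is $0$ for $j<m$, and $1$ for $j=m$. So $L$ annihilates the polynomials of degree less than $m$, and $\int t^m\,dL=2^{1-m}$. Thus:
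$$|\widehat L(s)|^2\sim\frac{4^{1-m}}{(m!)^2}\,s^{2m}\quad\text{as }s\to0$$

Let $W$ be the image of $L\otimes L$ under $(a,b)\mapsto a-b$. This measure lives on $[-2,2]$, its total variation is at most $1$, and $\widehat W=|\widehat L|^2$. It annihilates the polynomials of degree at most $2m-1$.

Next, let $U=(-1)^mT_{2m-1}$. The nonzero coefficients of a Chebyshev polynomial alternate in sign, so we can write:
$$U(t)=\sum_{j=1}^m(-1)^jc_jt^{2j-1},\qquad c_j>0,\qquad c_m=4^{m-1}$$

We define our spline by the following formula:
$$\Psi(t)=\int U(t-y)1_{\{t>y\}}\,dW(y)$$

For $1\leq j\leq m$, the function $\int(t-y)_+^{2j-1}dW(y)$ vanishes outside $[-2,2]$, and its distributional derivative of order $2j$ is $(2j-1)!\,W$. So its Fourier transform is $(-1)^j(2j-1)!\,\widehat W(s)/s^{2j}$. When summing over $j$ the signs cancel, and we get:
$$\widehat\Psi(s)=\sum_{j=1}^mc_j(2j-1)!\,\frac{|\widehat L(s)|^2}{s^{2j}}$$

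In particular $\widehat\Psi\geq0$. As $s\to0$ only the term $j=m$ survives, so $\widehat\Psi(0)=b_m$.

Now put $\varepsilon(y)=-1$ for $y<0$ and $\varepsilon(y)=1$ for $y\geq0$, and move the knots:
$$\Psi^*(t)=\int U(t-y)1_{\{t>\varepsilon(y)\}}\,dW(y)$$

This function vanishes for $t\leq-1$. It also vanishes for $t>1$, because $W$ annihilates $U(t-\cdot)$. On $(-1,1]$ it is equal to the following polynomial, of degree at most $2m-1$:
$$P(t)=\int_{\{y<0\}}U(t-y)\,dW(y)$$

For fixed $y\in[-2,2]$, the indicators in $\Psi$ and $\Psi^*$ differ only when $t$ lies between $y$ and $\varepsilon(y)$. This interval has length at most $1$. On it we have $|t-y|\leq1$, hence $|U(t-y)|\leq1$. It follows that $\|\Psi-\Psi^*\|_1\leq1$.

Since $Q$ is the real part of $\widehat{\Psi^*}$, we obtain $1+Q\geq\widehat\Psi$, which gives both assertions.
\end{proof}

The rest is the usual spectral argument. We put $\Lambda_R=[-R,R]^n$, and we compute upper densities along these cubes.

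\begin{theorem}
Let $v(R)$ be the supremum of the measures of the free subsets of $\Lambda_R$. Then:
$$\limsup_{R\to\infty}\frac{v(R)}{|\Lambda_R|}\leq\frac{1}{b_m}$$
\end{theorem}

\begin{proof}
Let $Q$ be as in Lemma 5.1, and fix $0<b<b_m$. We have $1+Q(|\xi|)\geq b$ near the origin. So there is a Schwartz function $\omega$ with $\int\omega=1$, such that $b|\widehat\omega(\xi)|^2\leq1+Q(|\xi|)$ everywhere.

Let $A\subset\Lambda_R$ be free. By Theorem 4.3 the function $Q(|\xi|)$ is null for $A$, and so:
$$|A|=\langle1_A,\Op(1+Q(|\xi|))1_A\rangle\geq b\,\|1_A*\omega\|_2^2$$

Fix $0<\eta<1$, and choose $r$ such that the integral of $|\omega|$ outside $\Lambda_r$ is at most $\eta$. Then the integral of $1_A*\omega$ over $\Lambda_{R+r}$ has modulus at least $(1-\eta)|A|$. By the Cauchy--Schwarz inequality:
$$|A|\geq b\,(1-\eta)^2\,\frac{|A|^2}{|\Lambda_{R+r}|}$$

Thus $v(R)\leq|\Lambda_{R+r}|/(b(1-\eta)^2)$. We let $R\to\infty$, and then $\eta\to0$ and $b\to b_m$.
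\end{proof}

\begin{corollary}
Both $m_1(\R^{2m+1})$ and $m_1(\R^{2m+2})$ are at most $1/b_m$.
\end{corollary}

\begin{proof}
A bounded set avoiding distance $1$ is free, and this settles the odd case. In the even case, we apply Theorem 5.2 to the slices parallel to a face of the cube.
\end{proof}

\section{Colorings}

Here we pass from densities to arbitrary colorings. The scheme is to average a coloring over the translations, as in \cite{fkw}, and then to keep only the continuous characters in its spectrum.

This scheme is not ours. We recall its use for colorings of the plane in a 2026 preprint by OpenAI, which we have not been able to consult, and from which no statement is used. For $n\geq5$ it can be carried out with the following two known facts about lattice points. We write $e(t)=e^{2\pi it}$.

\begin{proposition}
Let $n\geq5$. For a positive integer $q$, let $S_q=\{z\in\Z^n:|z|=q\}$, and let $s_q(\theta)$ be the average of $e(\theta\cdot z)$ over $z\in S_q$.
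\begin{enumerate}
\item For each $\xi\in\R^n$ we have $s_q(\xi/q)\to\int e(\xi\cdot v)\,d\sigma(v)$ as $q\to\infty$.

\item For each $\eta>0$ there are positive integers $k,K$ such that, for all large $q$ and all $\theta\in\R^n$, the inequality $|s_q(\theta)|>\eta$ implies $\dist(k\theta,\Z^n)\leq K/q$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assertion (1) is the equidistribution of lattice points on spheres \cite{pom}. Assertion (2) is the qualitative form of Magyar's exponential sum estimate \cite{mag}, based on the circle method decomposition in \cite{msw}. See also \cite{lma}.
\end{proof}

Let $\mathcal G$ be the compact group of all the characters of the discrete group $\Q^n$. Let $\mathcal G_0\subset\mathcal G$ be the set of characters $x\mapsto e(\xi\cdot x)$, with $\xi\in\R^n$. This set is $\sigma$-compact, hence Borel, and we regard its elements as functions on $\R^n$.

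\begin{lemma}
Let $n\geq5$, let $\gamma\in\mathcal G\setminus\mathcal G_0$, and fix an integer $l\geq1$. As $q\to\infty$ through the factorials, the averages of $\gamma$ over the sets
$$q^{-1}S_q\qquad\text{and}\qquad E_{q,l}=q^{-1}\Z^n\cap[0,1/l)^n$$
both tend to $0$.
\end{lemma}

\begin{proof}
Choose $\theta_q\in\R^n$ such that $\gamma(z/q)=e(\theta_q\cdot z)$ for $z\in\Z^n$. Assume that one of the two averages has modulus greater than $\eta>0$, for infinitely many $q$.

Then there are $k,K$ such that $\dist(k\theta_q,\Z^n)\leq K/q$ for infinitely many $q$. For the first average this is Proposition 6.1 (2). The second average is a product of $n$ normalized geometric sums, bounded by $\min(1,l/(2q\dist(\theta_{q,i},\Z)))$, so here we can take $k=1$.

For these $q$ we can write $k\theta_q\equiv k\xi_q/q$ modulo $\Z^n$, with $|\xi_q|\leq K/k$. Along a subsequence, $\xi_q$ converges to a vector $\xi$. Given $x\in\Q^n$, for all large factorials $q$ we have $qx/k\in\Z^n$, and so:
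$$\gamma(x)=e(k\theta_q\cdot qx/k)=e(\xi_q\cdot x)$$

In the limit we get $\gamma(x)=e(\xi\cdot x)$, which contradicts $\gamma\notin\mathcal G_0$.
\end{proof}

\begin{theorem}
Let $n\geq5$ and $r=\chi(\Q^n)$. Then every cube $\Lambda_R\subset\R^n$ contains a free set of measure at least $|\Lambda_R|/r$.
\end{theorem}

\begin{proof}
The proper $r$-colorings of $\Q^n$ form a nonempty compact metrizable space $\Omega$, on which the abelian group $\Q^n$ acts by translations. By the Markov--Kakutani theorem there is an invariant probability measure on $\Omega$.

Pick a color appearing at the origin with probability $a\geq1/r$, and let $X_x$ be the indicator of the event that $x$ has this color. By Bochner's theorem there is a finite positive measure $\tau$ on $\mathcal G$ such that:
$$\mathbb E(X_xX_y)=\int_{\mathcal G}\gamma(x-y)\,d\tau(\gamma)$$

The functions $\gamma\mapsto\gamma(x)$ span a dense subspace of $L^2(\tau)$. So there is a linear isometry $L^2(\tau)\to L^2(\Omega)$, sending each of them to the corresponding $X_x$. For $x\in\R^n$, let $Y_x$ be the image of the function equal to $\gamma(x)$ on $\mathcal G_0$, and to $0$ elsewhere. By dominated convergence, $x\mapsto Y_x$ is continuous from $\R^n$ to $L^2(\Omega)$.

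We first show that $0\leq Y_x\leq1$ and $\mathbb E(Y_x)=a$. By Lemma 6.2 outside $\mathcal G_0$, and by Riemann sums on $\mathcal G_0$, we have the following bounded pointwise convergence, with $q$ running through the factorials:
$$\lim_{l\to\infty}\lim_{q\to\infty}\frac{1}{\#E_{q,l}}\sum_{y\in E_{q,l}}\gamma(y)=1_{\mathcal G_0}(\gamma)$$

So for $x\in\Q^n$, the variable $Y_x$ is a limit in $L^2$ of averages of the variables $X_{x+y}$. This proves both properties for rational $x$, and by continuity they hold for all $x$.

Next, the colorings being proper, we have $\mathbb E(X_vX_0)=0$ for every $v\in q^{-1}S_q$. We average over $v$ and we let $q\to\infty$. By Lemma 6.2, Proposition 6.1 (1) and dominated convergence, we get $\int_{\mathcal G_0}\int\gamma(v)\,d\sigma(v)\,d\tau(\gamma)=0$. In other words:
$$\int\mathbb E(Y_xY_{x+v})\,d\sigma(v)=0\quad\text{for all }x\in\R^n$$

Being continuous in $L^2$, the process $Y$ has a jointly measurable version, with values in $[0,1]$. By Fubini's theorem, almost surely we have:
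$$\int_{\Lambda_R}\int Y_xY_{x+v}\,d\sigma(v)\,dx=0$$

Thus the random set $\{x\in\Lambda_R:Y_x>0\}$ is almost surely free. Its expected measure is at least $\mathbb E\int_{\Lambda_R}Y_x\,dx=a|\Lambda_R|$, so one of its realizations has the required size.
\end{proof}

For $n=2m+1\geq5$, Theorems 5.2 and 6.3 give $\chi(\Q^n)\geq b_m$. The even case follows from $\Q^{2m+1}\subset\Q^{2m+2}$. By Stirling's formula we have $b_m\sim4^m/(2\sqrt\pi\,m^{3/2})$, so together with Corollary 5.3 this proves Theorem B.

\section{Product-free sets}

In this section the two-row integral is replaced by a convolution over the whole group. As in section 2, one vanishing integral can be differentiated a number of times proportional to the rank. The Chebyshev polynomial is replaced by the Taylor polynomial of the heat semigroup.

Let $G$ be a compact connected Lie group with simple Lie algebra. We use the bi-invariant metric for which the long roots have squared length $2$, and we let $\rho$ be the half-sum of the positive roots. The dual Coxeter number $h$ is $n$ for $SU_n$, and $n-2$ for $SO_n$ with $n\geq5$. In this normalization we have the following standard facts, for any weight $\lambda$ and any positive root $\alpha$:
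$$\sum_{\beta>0}\langle\lambda,\beta\rangle^2=h|\lambda|^2,\qquad0<\langle\rho,\alpha\rangle<h,\qquad\operatorname{Ric}=h/2$$

For a highest weight $\lambda$, the eigenvalue of $-\Delta$ on the corresponding Peter--Weyl component, and the dimension of the representation, are given by:
$$c_\lambda=\langle\lambda,\lambda+2\rho\rangle,\qquad d_\lambda=\prod_{\alpha>0}\left(1+\frac{\langle\lambda,\alpha\rangle}{\langle\rho,\alpha\rangle}\right)$$

\begin{lemma}
With $m=\lfloor h/16\rfloor$ we have $c_\lambda^m\leq h^{2m}\sqrt{d_\lambda}$, for every highest weight $\lambda$.
\end{lemma}

\begin{proof}
Put $X=c_\lambda/h^2$. There is nothing to prove if $X\leq1$, so assume $X>1$. With $y_\alpha=\langle\lambda,\alpha\rangle/h\geq0$ and $z_\alpha=y_\alpha+y_\alpha^2$, we have:
$$\sum_{\alpha>0}z_\alpha=\frac{2\langle\lambda,\rho\rangle+|\lambda|^2}{h}=hX$$

Also $y_\alpha^2\leq2|\lambda|^2/h^2\leq2X$, and so $z_\alpha\leq4X$. By the dimension formula, and by the concavity of the logarithm:
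$$2\log d_\lambda\geq\sum_{\alpha>0}\log(1+z_\alpha)\geq\frac{\log(1+4X)}{4X}\sum_{\alpha>0}z_\alpha\geq\frac h4\log X$$

Thus $\sqrt{d_\lambda}\geq X^{h/16}\geq X^m$, as claimed.
\end{proof}

\begin{lemma}
Assume $h\geq16$ and $AB\cap C=\emptyset$, and let $\psi=1_A*1_B$. For $t\geq0$ we have:
$$\langle1_C,e^{t\Delta}\psi\rangle\leq\frac{(th^2)^m}{m!}$$
\end{lemma}

\begin{proof}
By Plancherel's formula and the submultiplicativity of the Hilbert--Schmidt norm, the Peter--Weyl components of $\psi$ satisfy:
$$\|\psi_\lambda\|_2\leq d_\lambda^{-1/2}\,\|(1_A)_\lambda\|_2\,\|(1_B)_\lambda\|_2$$

By Lemma 7.1 we get $\|\Delta^m\psi\|_2\leq h^{2m}$, and in particular $\Delta^j\psi\in L^2$ for all $j\leq m$. Now $\psi$ vanishes on $C$, so by repeated use of Lemma 1.3 (2) all these functions vanish almost everywhere on $C$. Therefore:
$$\langle1_C,e^{t\Delta}\psi\rangle=\Big\langle1_C,\Big(e^{t\Delta}-\sum_{j<m}\frac{(t\Delta)^j}{j!}\Big)\psi\Big\rangle$$

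For $x\geq0$ we have $|e^{-x}-\sum_{j<m}(-x)^j/j!|\leq x^m/m!$. So the right side is at most $t^m\|\Delta^m\psi\|_2/m!$, and the result follows.
\end{proof}

For the lower bound we use Borell's reverse hypercontractivity \cite{bor}. We recall the argument, in order to fix the constants.

\begin{lemma}
Let $f,g:G\to[0,1]$ be measurable, let $t>0$, and put $p=1-e^{-ht/2}$. Then:
$$\langle f,e^{t\Delta}g\rangle\geq\left(\int f\,d\mu\int g\,d\mu\right)^{1/p}$$
\end{lemma}

\begin{proof}
By approximation we may assume that $g$ is bounded away from $0$. Since $\operatorname{Ric}=h/2$, the Bakry--\'Emery criterion \cite[Section 5.7]{bgl} gives the logarithmic Sobolev inequality $\operatorname{Ent}(F^2)\leq(4/h)\int|\nabla F|^2d\mu$.

Let $u=e^{s\Delta}g$ and $r=1-(1-p)e^{hs}$, so that $r'=-h(1-r)$. With $\|u\|_r=(\int u^r)^{1/r}$, extended by continuity at $r=0$, we have for $r\neq0$:
$$\Big(\int u^r\Big)\frac{d}{ds}\log\|u\|_r=\frac{r'}{r^2}\operatorname{Ent}(u^r)+(1-r)\int u^{r-2}|\nabla u|^2$$

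This is nonnegative, by the logarithmic Sobolev inequality for $F=u^{r/2}$. At $s=0$ we have $r=p$, and at $s=t$ we have $r=p/(p-1)$. So the reverse H\"older inequality gives:
$$\langle f,e^{t\Delta}g\rangle\geq\|f\|_p\,\|e^{t\Delta}g\|_{p/(p-1)}\geq\|f\|_p\,\|g\|_p$$

We conclude by using $f^p\geq f$ and $g^p\geq g$.
\end{proof}

\begin{theorem}
If $AB\cap C=\emptyset$, then $\mu(A)\mu(B)\mu(C)\leq e^{-h/20000}$.
\end{theorem}

\begin{proof}
We may assume that $B$ is nonempty. Then $C$ is disjoint from a translate of $A$, so $\mu(A)\mu(C)\leq1/4$. This settles the case $h<16$.

For $h\geq16$ we have $m\geq h/32$. We take $t=1/(250h)$, so that $p=1-e^{-1/500}\geq1/501$. The function $\psi=1_A*1_B$ takes values in $[0,1]$, and has mean $\mu(A)\mu(B)$. By Lemmas 7.3 and 7.2, and by $m!\geq(m/e)^m$, we get:
$$(\mu(A)\mu(B)\mu(C))^{501}\leq\langle1_C,e^{t\Delta}\psi\rangle\leq\left(\frac{32e}{250}\right)^m\leq e^{-m}\leq e^{-h/32}$$

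Since $32\cdot501<20000$, this proves the theorem.
\end{proof}

With $A=B=C$ we obtain the last assertion of Theorem C. An exponential bound is the best possible, as shown by the standard example $\{\operatorname{Re}u_{11}<-1/2\}$. This set has measure at least $e^{-O(n)}$ in $SO_n$ and in $SU_n$. It is product-free, because three unit vectors cannot have all their real scalar products below $-1/2$.

\begin{corollary}
If $\mu(A)\mu(B)\mu(C)>e^{-h/20000}$, then $ABC=G$.
\end{corollary}

\begin{proof}
For any $g\in G$, Theorem 7.4 shows that $AB$ meets $gC^{-1}$.
\end{proof}

\section{Concluding remarks}

The three proofs rest on the same fact. The averaging operator which detects the forbidden configuration gains a number of derivatives proportional to $n$, and each derivative gives a new constraint. On the sphere and in $\R^n$ these constraints are the original one in lower formal dimensions, in the spirit of \cite{bcs}. The method needs many derivatives, and it gives nothing new for the plane or for $S^2$.

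Several questions remain open. The first is the exact double cap conjecture, where only a constant factor is now missing. The second is the removal of the factor $n^{3/2}$ from the bound on $m_1(\R^n)$. The third is the growth rate of $\chi(\R^n)$, whose base now lies between $2$ and $3$. Finally, we have not tried to optimize the constant in Theorem C, and we do not know whether the set $\{\operatorname{Re}u_{11}<-1/2\}$ gives the correct exponent.

\end{document}
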